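# Kolmogorov diffeomorphisms that are not Bernoulli on every closed three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed connected 3-manifold carries a $C^\infty$ volume-preserving diffeomorphism that has the Kolmogorov property but is not isomorphic to a Bernoulli shift. By Pesin's theorem no such map exists on a surface, and the lowest-dimensional examples previously known were on $\mathbb T^4$. This settles the remaining dimension.

## 1. Introduction

A measure-preserving transformation is *Kolmogorov* (K) if its Pinsker σ-algebra, the largest factor of zero entropy, is trivial. Fenley and Potrie [FP] proved that every volume-preserving $C^{1+}$ partially hyperbolic diffeomorphism of a closed 3-manifold with non-solvable fundamental group is K. The last step in the ergodic hierarchy is the Bernoulli property, under which entropy determines a system up to isomorphism. On surfaces this step is automatic, by Pesin [P]. Whether it is automatic in dimension three has been a long-standing question.

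Ornstein [O] constructed the first K-automorphism that is not Bernoulli. Katok [K2] gave the first smooth example, in dimension eight. His method, and that of Rudolph [R], reach dimension five. Kanigowski, Rodriguez Hertz and Vinhage [KRV] obtained examples on $\mathbb T^4$. All these smooth examples are skew products over Anosov maps. As explained in [KRV], that approach cannot work in dimension three, where the fibre would be a circle acted on by isometries. Ponce, Tahzibi and Varão [PTV] obtained positive results for certain partially hyperbolic maps of $\mathbb T^3$. The three-dimensional problem is recorded as open in [KRV, PTV, GK], and Dolgopyat, Kanigowski and Rodriguez Hertz [DKR, §1.2] single it out as a classical question of central importance.

**Theorem.** *Let $M$ be a closed connected smooth 3-manifold with a smooth positive probability density $\mathrm{vol}$. There is a $C^\infty$ diffeomorphism of $M$ preserving $\mathrm{vol}$ that is K and is not isomorphic to a Bernoulli shift.*

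Our examples have one positive, one zero and one negative Lyapunov exponent. They are not partially hyperbolic, and we do not decide whether all the systems in [FP] are Bernoulli.

**Outline.** Our maps preserve a singular foliation by surfaces, defined by a closed 1-form with periods $1$ and $\alpha$, and are hyperbolic along its leaves. For irrational $\alpha$, a Hopf argument gives the K property.

For rational $\alpha$ the leaves are closed and orbits drift around them. We insert *traps*, regions of very slow motion, so that orbits on different leaves go around at different rates. We then perturb $\alpha$, so that orbits wander slowly among these leaves, and repeat. In the limit, at arbitrarily long time scales, there are two large families of orbits that cannot be matched in Hamming distance.

The main technical points are that the traps can be made smooth in three dimensions, and that the hyperbolic estimates are uniform in their depth.

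The slow-down of a toral automorphism and the transfer to arbitrary manifolds follow Katok [K1]. Distinguishing orbits by accumulated delays is in the spirit of [O] and [KRV]. Successive rational approximation goes back to Anosov and Katok [AK].

**Facts from Pesin theory.** Let $F$ be a $C^\infty$ diffeomorphism of a closed manifold preserving a smooth volume. We use the following facts and their stable counterparts; see [P] and [LY, Theorem B and Corollary 6.1.4].

- **(P1)** Almost every $\xi$ has a smooth immersed unstable manifold $W^u(\xi)$, tangent to the sum $E^u(\xi)$ of the Oseledets spaces with positive exponents.
- **(P2)** For a measurable partition into open pieces of unstable manifolds, the conditional measures have densities. The ratio of the density at $\xi'$ to that at $\xi$ is $\prod_{i\ge1}J^u(F^{-i}\xi)/J^u(F^{-i}\xi')$, where $J^u$ is the unstable Jacobian.
- **(P3)** Every set in the Pinsker σ-algebra agrees mod 0 with a measurable union of unstable manifolds.

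We write $\mathbb T=\mathbb R/\mathbb Z$, and $S_n$ for Birkhoff sums.

## 2. A family of diffeomorphisms

### 2.1. The surface map

Let $\Sigma=\mathbb T^2/\{\pm1\}$. It is a flat sphere with four cone points $e_0,\dots,e_3$ and area $dz$. Put
$$B=\begin{pmatrix}1&2\\2&3\end{pmatrix},\qquad A=B^2 .$$
Both maps fix every $e_i$. In orthonormal eigencoordinates, $A(x,y)=(\lambda x,y/\lambda)$ with $\lambda=(2+\sqrt5)^2$. Let $\ell=\log\lambda$. In coordinates centred at a cone point, write $s=x^2+y^2$.

Fix disjoint embedded discs $D_i=\{s\le r_0^2\}$ around the $e_i$. Fix a smooth map $u:\Sigma\setminus\{e_1,e_2\}\to\mathbb T$ that vanishes on $D_0\cup D_3$ and equals $\pm\pi^{-1}\arg(x+iy)$ on $D_1$ and $D_2$, with opposite signs. It is a homotopy equivalence.

Let $r=r_0/(10\lambda^2)$ and $0<s_0<s_1<s_2\ll r^2$. The required smallness of $s_2$ depends only on $r$. Around $e_i$ define
$$Q_i=\{|x|,|y|\le2\lambda r\},\qquad K_i=\{|x|,|y|\le r,\ |xy|\le s_2\},$$
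and let $G=\Sigma\setminus\bigcup K_i$.

Let $\rho(s)\ge1$ be smooth for $s>0$ and equal to $1$ for $s\ge s_2$. To *slow down $A$ at $e_i$ by $\rho$* means to replace $A$ on $Q_i$ by the time-one map of
$$X_\rho=\frac{\ell}{\rho(s)}(x\partial_x-y\partial_y).$$
This changes $A$ only within $\{s\le\lambda^2s_2,\ |xy|\le s_2/2\}\subset\operatorname{int}K_i$. The new map preserves $\rho\,dz$.

Fix a smooth convex function $\sigma$ on $\mathbb R$, zero on $(-\infty,0]$ and positive on $(0,\infty)$, with $\sigma'=1$ wherever $\sigma\ge s_0$. Put $\rho_*=1/(\sigma'\circ\sigma^{-1})$, extended by $1$ outside the discs. Let $g_*$ be $A$ slowed down by $\rho_*$ at all four cone points.

Near $e_i$ use the smooth chart $\sqrt I e^{i\nu}$, where $s=\sigma(I)$ and $\nu=2\arg(x+iy)$. Then
$$\rho_*dz=\tfrac14\,dI\,d\nu,\qquad X_{\rho_*}=2\ell\big(\sigma(I)\cos\nu\,\partial_I-\sigma'(I)\sin\nu\,\partial_\nu\big).\tag{2.1}$$
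Since $\sigma$ is flat at $0$, the map $g_*$ is smooth and preserves a smooth area.

We next define the displacement of $u$. Since $B$ reverses orientation and fixes $e_1,e_2$, the map $u\circ B+u$ has a continuous real lift $\hat u$. Then $\hat u\circ B-\hat u$ is a real lift of $u\circ A-u$. It vanishes at $e_0,e_3$, hence on $Q_0\cup Q_3$.

Near $e_1,e_2$ the function $\hat u$ is constant on rays, so this lift vanishes on the axes. On $Q_1\cup Q_2$ it is therefore the increment of $u$ along the linear trajectory. Replacing it there by the increment along the slowed trajectory gives a bounded real lift of $u\circ g_*-u$.

Let $R$ be a $C^1$-small nontrivial twist of $D_1$, rotating by a nonnegative angle that depends on $s$ and is supported in $\{r_0^2/2<s<r_0^2\}$. Composing with $R$ changes the mean displacement by a nonzero amount. So for $g=g_*$ or $g=R\circ g_*$, the resulting lift $\varphi$ of $u\circ g-u$ has nonzero mean. Replacing $u$ by $-u$ if necessary, we have
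$$v:=\int_\Sigma\varphi\,\rho_*\,dz>0,\qquad \varphi=0\text{ on }Q_0\cup Q_3.\tag{2.2}$$

### 2.2. Traps

Fix a smooth convex function $\tau$, zero on $(-\infty,0]$ and equal to $e^{-1/t}$ for small $t>0$. For small $t>0$,
$$\tau\le\tau',\qquad |\tau^{(j)}|\le C_{j,\epsilon}\,\tau^{1-\epsilon}\quad(j\ge1,\ \epsilon>0).\tag{2.3}$$
Put $\chi(s)=\tau(s-s_1)$ and
$$\Theta_0(s,\zeta)=\tau(\chi(s)+\zeta)-\tau(\chi(s)-\zeta).$$
For each $s$ this is an increasing homeomorphism in $\zeta$. Let $\psi(s,\theta)$ be the value of $\partial_\zeta\Theta_0$ at the point where $\Theta_0=\theta$. It vanishes exactly on
$$\mathcal S=\{s\le s_1,\ \theta=0\},$$
and $\psi\ge\tau'(\chi+|\zeta|)$. Choose $t_0>0$ so small that $\{\psi\le t_0\}\subset\{s<s_2,\ |\theta|<1/4\}$.

Fix a smooth nondecreasing $\kappa$ with $\kappa(t)=t$ near $0$ and $\kappa(t)=1$ for $t\ge t_0$. Fix a smooth nonincreasing $W\ge0$, equal to $1$ on $[0,s_0]$ and to $0$ near $[s_1,\infty)$.

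Call $a:\mathbb T\to[0,\infty)$ *admissible* if it is supported in $[0,1/4]$, is smooth off $0$, and satisfies
$$\int a\le1,\qquad \theta a(\theta)\le1,\qquad \theta^{j+1}a^{(j)}(\theta)=O(\theta^{-\epsilon})\ \text{ as }\theta\downarrow0,\text{ for all } j,\ \epsilon>0 .$$
Define
$$\rho_a(s,\theta)=\frac1{\kappa(\psi(s,\theta))}+W(s)a(\theta),$$
regarded as a function of $\theta\in\mathbb T$. Let $g_\theta$ be defined like $g$, but slowed down at $e_0$ by $\rho_*\rho_a(\cdot,\theta)$, with zero velocity on $\mathcal S$. For $\alpha\in\mathbb R$ set
$$F(z,\theta)=F_{\alpha,a}(z,\theta)=(g_\theta(z),\ \theta+\alpha\varphi(z)).$$

Let $\mu=\mu_a$ have density $\rho_*\rho_a$ on $D_0\times\mathbb T$ and $\rho_*$ elsewhere, with respect to $dz\,d\theta$. Then $F$ preserves $\mu$. Indeed, on $K_0\times\mathbb T$ it fixes $\theta$ and preserves the measure on each slice. Elsewhere it is a skew product of rotations, and the density is independent of $\theta$ at both source and target.

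Since $u\circ g_\theta-u=\varphi$ mod 1, the map $F$ also preserves the closed form $d\theta-\alpha\,du$. The integral surfaces of this form will be called *leaves*.

From now on, **constants are independent of $\alpha$, $a$ and $\theta$** unless stated otherwise.

**Lemma 1.** *There is a smooth structure on $\Sigma\times\mathbb T$ in which $F$ is a $C^\infty$ diffeomorphism and $\mu$ is a smooth positive volume. It is diffeomorphic to the product structure by a map equal to the identity outside $K_0\times\mathbb T$.*

*Proof.* Away from $\mathcal S$, use the product structure. Near $e_1,e_2$, the map $F$ is the time-one map of $X_{\rho_*}+\alpha(X_{\rho_*}u)\partial_\theta$, which is smooth by (2.1).

Near $\mathcal S$, put $\mathcal A(\theta)=\int_0^\theta a$ and define $t(s,\zeta)$ and $\Theta$ by
$$t+W(s)\mathcal A(\tau(t))=\zeta+\chi(s),\qquad \Theta(s,\zeta)=\tau(t)-\tau(\chi(s)-\zeta).$$
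We claim that $\Theta$ is smooth. By (2.3) and admissibility, every derivative of $\mathcal A\circ\tau$ is $O(\tau^{-\epsilon})$ for every $\epsilon>0$; here the constants may depend on $a$. The left side of the equation for $t$ has $t$-derivative at least $1$. Implicit differentiation therefore bounds every derivative of $t(s,\zeta)$ by $O(\tau(t)^{-\epsilon})$ on $\{t>0\}$. So all derivatives of $\tau(t(s,\zeta))$ tend to zero as $t\downarrow0$, which proves the claim.

We have $\Theta=\Theta_0$ unless $W>0$ and $\zeta>0$. In that case $\chi=0$ and $1/\Theta_\zeta=1/\tau'(t)+Wa(\Theta)$. Hence near $\mathcal S$,
$$\rho_a(s,\Theta)\,\Theta_\zeta=1 .$$
The map $(z,\zeta)\mapsto(z,\Theta)$ is a homeomorphism onto a neighbourhood of $\mathcal S$, and a diffeomorphism off $\mathcal S$. Declare $(z,\zeta)$ to be a smooth chart there. In this chart $\mu=\rho_*dz\,d\zeta$, and the vector field defining $F$ is
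$$\Theta_\zeta X_{\rho_*}-(X_{\rho_*}\Theta)\,\partial_\zeta .$$
Both are smooth.

Finally, let $c$ be a cutoff supported in this chart and equal to $1$ near $\mathcal S$. For small $\epsilon>0$, the function $\theta+\epsilon c\zeta$ has positive derivative along the fibres. So $(z,\theta+\epsilon c\zeta)$ is the required diffeomorphism. ∎

We do not normalize $\mu$. Since $\int a\le1$, its total mass lies in a fixed interval $[c_-,c_+]$ with $0<c_-\le1$.

**Lemma 2.** *Let $\rho=\rho_*$, or $\rho=\rho_*\rho_a(\cdot,\theta)$ with $\theta\ne0$. The function*
$$\Delta(h)=-\log h+\int_{\mathbb R}\big(\rho(2h\cosh2t)-1\big)\,dt$$
*satisfies $-\Delta'(h)\ge1/h$ and $|\Delta''(h)|\le C\Delta'(h)^2$ for $0<h<2s_2$.*

*Proof.* Write $\mathsf D=s\partial_s$. We first show that
$$\mathsf D\rho\le0,\qquad \rho\ge cs^{-1/2},\qquad |\mathsf D\rho|+|\mathsf D^2\rho|\le C\rho^{3/2}.\tag{2.4}$$

The Landau–Kolmogorov inequalities on $(-\infty,I]$, with monotonicity of $\sigma$ and $\sigma'$, give $\sigma'\le C\sigma^{1/2}$ and $|\sigma''|,|\sigma'''|\le C(\sigma')^{3/4}$. Also $\mathsf D=(\sigma/\sigma')\partial_I$ and $\sigma/\sigma'\le I$. This gives (2.4) for $\rho_*=1/\sigma'$.

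The factor $\rho_a\geq1$ is independent of $s$ for $s\le s_0$, while $\rho_*=1$ for $s\ge s_0$. It remains to check the first and third inequalities for $\rho_a$. Put $\tau_\pm^{(j)}=\tau^{(j)}(\chi\pm\zeta)$, so that $\psi=\tau'_++\tau'_-$. Differentiation at fixed $\theta$ gives
$$\partial_\chi(\chi\pm\zeta)=\frac{2\tau'_\mp}{\psi},\qquad \partial_\chi\psi=\frac{2(\tau''_+\tau'_-+\tau''_-\tau'_+)}{\psi}\ge0 .$$
By (2.3), on $\{\psi\le t_0\}$ we have $|\partial_\chi\psi|\le C\psi^{3/4}$ and $|\partial^2_\chi\psi|\le C\psi^{1/2}$. This handles the term $1/\kappa(\psi)$.

The term $Wa$ is nonincreasing in $s$, and its first two $s$-derivatives are $O(1/\theta)$. On its support, $\psi=\tau'(\tau^{-1}\theta)\le C\theta^{2/3}$, so $1/\theta\le C\rho_a^{3/2}$. This proves (2.4).

Since $\frac d{dt}\log\cosh2t\le2$,
$$-h\Delta'(h)=1-2\int_0^\infty(\mathsf D\rho)(2h\cosh2t)\,dt\ge\rho(2h).$$
The integrand is supported in an interval of length $O(1+|\log h|)$. Differentiating once more and using (2.4),
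$$h^2|\Delta''(h)|\le C\rho(2h)^{3/2}(1+|\log h|)\le C'\rho(2h)^2 .\qquad∎$$

## 3. Uniform hyperbolic estimates and the K property

Almost every orbit enters $G\times\mathbb T$. Let $P$ be the first return map to this set. We discard the null set of orbits that meet $\{\theta=0\}$ or the axes in some $K_i$.

On the leaves we use the flat coordinates $(x,y)$. A *u-graph of radius $d$* through $\xi$ is a smooth curve $y=f(x)$, $|x-x(\xi)|<d$, in the leaf of $\xi$, with $|f'|\le2$.

**Lemma 3.** *There are $\delta\in(0,1/2)$ and $C_0$ with the following property. Suppose $P\xi=F^n\xi$, and let $\gamma$ be a u-graph of radius $d\le\delta$ through $\xi$. Then $F^n\gamma$ contains a u-graph $y_1=f_1(x_1)$ of radius $\min(\delta,2d)$ through $P\xi$. At corresponding points,*
$$|f_1'|\le\tfrac14,\quad |f_1''|\le\tfrac12|f''|+C_0,\quad \Big|\frac{dx_1}{dx}\Big|\ge2,\quad \Big|\frac d{dx_1}\log\Big|\frac{dx_1}{dx}\Big|\Big|\le C_0(1+|f''|).$$
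*The same holds for $F^{-1}$, with $x$ and $y$ exchanged.*

*Proof.* If $n=1$, the map near $\xi$ is $A$ or $RA$ in flat coordinates, and the assertions are immediate.

Otherwise the orbit passes through one $K_i$. Assume by symmetry that $x,y>0$, and put $h=xy$. For small $\delta$, the graph satisfies $r/2\le y\le2\lambda r$ and $|h|<2s_2$. Work on the maximal subarc through $\xi$ on which $|x_1-x_1(P\xi)|<\delta$. There $r/2\le x_1\le2\lambda r$ and $h>0$.

Parametrize a trajectory as $(\sqrt he^t,\sqrt he^{-t})$. The elapsed time is $\ell^{-1}\int\rho\,dt$. Thus $X=\log x_1$ and $Y=\log y$ satisfy
$$X=\ell n-\Delta(h)-Y .$$
For small $s_2$ we have $dh/dx=y+xf'\in[y/2,2y]$, so $h$ is a parameter on the arc. As a function of $h$, we have $|Y'|\le C_r$ and $|Y''|\le C_r(1+|f''|)$, where $C_r$ depends only on $r$.

By Lemma 2, for small $s_2$ we get $X'\ge|\Delta'|/2\ge1/(4s_2)$. Hence
$$0<h_X\le4s_2,\qquad \frac{|X''|}{X'^2}\le C(1+|f''|),\qquad |h_{XX}|=\frac{|X''|}{X'^3}\le C+C_rs_2^3|f''| .$$
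The image curve is $(e^X,he^{-X})$, so
$$f_1'=(h_X-h)e^{-2X},\qquad f_1''=(h_{XX}-3h_X+2h)e^{-3X},\qquad \frac{dx_1}{dx}=e^XX'(y+xf').$$
The four estimates follow once $s_2$ is small in terms of $r$. The expansion estimate gives the asserted radius. The proof for $F^{-1}$ is the same. ∎

Almost every orbit visits $G\times\mathbb T$ with positive frequency. By Lemma 3, there is therefore one positive and one negative exponent along the leaves. The third exponent is zero, since $d\theta-\alpha\,du$ is invariant. Moreover, on $G\times\mathbb T$ the direction $E^u$ has slope less than $1/2$ in absolute value, because all other leafwise directions expand under $P^{-1}$.

By (P2), almost every point of a typical unstable curve has tangent $E^u$. So this curve lies locally in a leaf and is a u-graph. Apply Lemma 3 along a backward $P$-orbit that returns infinitely often to a set where the initial radius and curvature are controlled. We conclude that for almost every $\xi\in G\times\mathbb T$, the curve $W^u(\xi)$ contains a u-graph $\gamma^u(\xi)$ of radius $\delta$, with $|f'|\le1/4$ and $|f''|\le2C_0$.

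Each inverse branch of $P$ contracts these graphs by a factor at least $2$ in the $x$-coordinate. Evaluate the product in (P2) along return times, and sum the last estimate of Lemma 3 as a geometric series. This gives:

> **(3.1)** The conditional density on $\gamma^u(\xi)$ with respect to $dx$ varies by at most a constant factor.

The same statements hold for the stable graphs $\gamma^s(\xi)$.

Let $\widetilde\Sigma$ be the infinite cyclic cover of $\Sigma\setminus\{e_1,e_2\}$, and let $\tilde u$ be a real lift of $u$. The preimage $\widetilde G$ of $G$ is connected. The map
$$\iota(\tilde z,\vartheta)=(z,\ \vartheta+\alpha\tilde u(\tilde z))$$
sends each $\widetilde\Sigma\times\{\vartheta\}$ to a leaf. On $\widetilde G\times\mathbb T$ it pulls $\mu$ back to $dz\,d\vartheta$.

A *small square* is an open square $V\subset\widetilde G$, with sides parallel to the axes and half-side less than $\delta/10$, whose concentric fivefold enlargement $V^+$ has closure embedded in $G$. For almost every $(z,z',\vartheta)\in V\times V\times\mathbb T$, the graphs $\gamma^s(\iota(z,\vartheta))$ and $\gamma^u(\iota(z',\vartheta))$ cross at a unique point of $\iota(V^+\times\{\vartheta\})$. Call this point $[z,z']_\vartheta$.

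**Lemma 4.** *For every Borel set $E$,*
$$\operatorname{Leb}\{(z,z',\vartheta):[z,z']_\vartheta\in E\}\le C_V\,\mu(E),$$
*where $C_V$ is independent of $\alpha$ and $a$.*

*Proof.* Restrict all graphs to $V^+$. For almost every $\vartheta$, their conditional measures disintegrate the area on the part of $V^+\times\{\vartheta\}$ that they cover. By (3.1), the densities are bounded above and below by positive constants depending only on $V$.

Fix such a $\vartheta$ and an unstable graph $\gamma$ through a point $z'\in V$. Let $S=\{z:[z,z']_\vartheta\in E\}$. By Lusin's theorem, $S$ has a compact subset of at least half its area on which the stable graphs vary continuously. Let $\mathcal K$ be the union of the closures of these graphs. It is compact, and $\mathcal K\cap\gamma\subset E$.

Each of these graphs crosses the strip of vertical half-width $\epsilon$ around $\gamma$ in a $y$-interval of length at least $\epsilon$. So $\mathcal K$ meets the strip in area at least $c\epsilon\operatorname{area}(S)$. By Fubini, some vertical translate of $\gamma$ by at most $\epsilon$ meets $\mathcal K$ in $x$-measure at least $\frac c2\operatorname{area}(S)$.

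Let $\epsilon\to0$. Since $\mathcal K$ is compact, the same bound holds for $\gamma$ itself. Thus
$$\operatorname{area}(S)\le C\operatorname{length}(E\cap\gamma).$$
Integrate over $z'$ and $\vartheta$, using (3.1) for the unstable graphs. ∎

For $\alpha=p/q$ in lowest terms, the function
$$\beta(z,\theta)=q\theta-p\,u(z)\in\mathbb T$$
is $F$-invariant. When taking integer parts, we represent $\beta$ in $[0,1)$.

**Proposition 5.** *If $\alpha$ is irrational, $F$ is K. If $\alpha=p/q$, every invariant function is almost everywhere a function of $\beta$.*

*Proof.* Let $f$ be the indicator of a Pinsker set. By (P3), off a null set $f$ is constant along both stable and unstable manifolds. By Lemma 4, the point $[z,z']_\vartheta$ almost surely avoids that null set. Hence $f\circ\iota$ depends only on $\vartheta$ over each small square, and therefore over the connected set $\widetilde G$. The deck transformation shows that this function is invariant under $\vartheta\mapsto\vartheta+\alpha$.

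If $\alpha$ is irrational, $f$ is thus constant on $G\times\mathbb T$. The same applies to every $f\circ F^n$. The sets $F^n(G\times\mathbb T)$ cover almost everything, and consecutive ones overlap in positive measure. So $f$ is constant.

If $\alpha=p/q$, then $f$ is a function of $q\vartheta=\beta$ on $G\times\mathbb T$. Invariant sets are Pinsker sets, and for them this identity extends along orbits. ∎

## 4. A uniform hitting estimate

A trajectory in $K_i$ stays in one quadrant. So there is a constant $L$ such that $|S_n\varphi(\xi)|\le L$ whenever $F^i\xi\notin G\times\mathbb T$ for $0<i<n$.

Fix a bounded connected open set $\mathcal B\subset\widetilde G$ containing $\widetilde G\cap\{|\tilde u|\le L\}$, with boundary contained in finitely many smooth compact arcs. Fix a round disc
$$H\subset\{r<y<\lambda r,\ 0<xy<s_0/4\}\subset Q_0,$$
and identify it with its lift on which $\tilde u=0$.

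Let $\alpha=p/q$ in lowest terms, and put
$$J=(1/q,2/q),\qquad \mathbf B=\iota(\mathcal B\times J),\qquad \mathbf H=H\times J .$$
Assume $q>2\sup_{\mathcal B}|\tilde u|$ and $q>2L$. Then $\iota$ is injective on $\mathcal B\times J$. We record two observations.

> **(4.1)** If $S_n\varphi(\xi)\ge(j+2)q$, the orbit of $\xi$ visits $\mathbf B$ at least $j$ times during $[0,n]$.

Indeed, almost every $\xi$ has the form $\iota(\tilde z,\vartheta)$ with $\vartheta\in J$. Along the lifted orbit, $\tilde u$ changes by $S_n\varphi$, and it changes by at most $L$ between consecutive visits to $\widetilde G$. Each such visit with $\tilde u$ within $L$ of $q\mathbb Z$ is a visit to $\mathbf B$.

> **(4.2)** After a visit to $\mathbf H$ at height $\theta$, and before the next visit, the orbit spends at least $a(\theta)/\ell-1$ iterates in $\{s\le s_0\}\times J\subset K_0\times J$.

Indeed, $h<s_0/4$, so $2h\cosh2t\le s_0$ on a $t$-interval of length greater than $1$. On that interval $\rho\ge a(\theta)$.

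**Lemma 6.** *For every $\epsilon>0$ there is $t\in\mathbb N$, independent of $a$ and $p/q$, such that the points of $\mathbf B$ whose first $t$ returns to $\mathbf B$ all avoid $\mathbf H$ have measure at most $\epsilon/q$.*

*Proof.* Let $\mathbb P$ be normalized $\mu$ on $\mathbf B$, and let $\xi_i$, $i\in\mathbb Z$, be the successive returns of $\xi$. Let $\pi(t)$ be the probability that $t$ consecutive returns avoid $\mathbf H$. Note that $\mu(\mathbf B)=\operatorname{area}(\mathcal B)/q$.

If the lemma fails, there is a sequence of systems and of times $t\to\infty$ along which $\pi(t)$ is bounded away from zero. Since $\pi$ is nonincreasing, the pigeonhole principle lets us decrease these times so that still $t\to\infty$, and
$$\pi(t)-\pi(7t)\to0 .$$
Let $U=\{\xi:\xi_i\in\mathbf H\text{ for some }|i|\le3t\}$. Then $\mathbb P(U^c)\ge\pi(7t)$ is bounded away from zero. We show that, on the contrary, $\mathbb P(U)\to1$.

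Call $\xi$ *regular* if both of the following hold.

1. For $t<|i|\le3t$, the point $\xi_i$ is at leafwise distance more than $2^{-t}$ from the boundaries of $\mathcal B$ and $H$.
2. If $\xi\in U$, each of the blocks $t<i\le2t$ and $-2t\le i<-t$ contains a return to $\mathbf H$.

The irregular points have probability at most $Ct2^{-t}+2(\pi(t)-\pi(7t))\to0$.

Suppose $\xi,\xi'$ are regular, each lies on the stable graph of the other, and $\xi'\in U$. At the $i$-th forward return of either point, the two orbits are within leafwise distance $2^{-i}$. Choose a time $n$ at which $\xi'$ makes its $i$-th return, with $t<i\le2t$, and lies in $\mathbf H$. By condition 1, $F^n\xi\in\mathbf H$ too.

This is at most the $3t$-th return of $\xi$. Otherwise the returns of $\xi$ numbered $t+1,\dots,3t$ would give $2t$ returns of $\xi'$ before time $n$, again by condition 1. Thus $\xi\in U$. Reversing time gives the same implication along unstable graphs.

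Call an open set $O\subset\mathcal B$ *full* if $\mathbb P(\iota(O\times J)\setminus U)\to0$. The disc $H$ is full. Let $V$ be a small square with $V^+\subset\mathcal B$, containing a nonempty full open set $O$. Choose $(z,z',\vartheta)$ uniformly in $V\times O\times J$. By Lemma 4, the laws of
$$\iota(z',\vartheta),\qquad [z,z']_\vartheta,\qquad \iota(z,\vartheta)$$
have uniformly bounded densities with respect to $\mathbb P$. With probability tending to one, all three points are regular and the first lies in $U$. Then so do the other two. Hence $V$ is full.

By connectedness, countably many full squares cover $\mathcal B$. So $\mathbb P(U)\to1$, a contradiction. ∎

## 5. The inductive step

In this section fix $F'=F_{p'/q',a'}$, where $a'$ vanishes near $0$. Write $\mu'$ and $\beta'$ for its invariant measure and invariant function. Let $\eta>0$ satisfy $\eta\le1/2$ and $\eta+\int a'\le1$.

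Given a smooth $b:\mathbb R\to[0,\eta]$ with compact support in $(1,2)$, consider
$$F=F_{p/q,\,a},\qquad a(\theta)=a'(\theta)+q\,b(q\theta),\qquad pq'-p'q=1.\tag{5.1}$$
All limits are taken as $q\to\infty$ through solutions of $pq'-p'q=1$. For large $q$ the function $a$ is admissible. Write $\mu$ and $\beta$ for the invariant measure and invariant function of $F$.

The old invariant now moves slowly:
$$\beta'\circ F=\beta'+\varphi/q .$$
The measure $\mu-\mu'$ is carried by the new trap $Z=\{s\le s_1\}\times J\subset K_0\times J$. Put $Z_n=S_n1_Z$.

Let $w_0$ be the density of $\beta'_*\mu'$. Choose a continuous positive function $w$ on $\mathbb T$ with $\|w-w_0\|_1<\gamma$, and let $\Omega:\mathbb R\to\mathbb R$ be a primitive of $w$. Define the *lag*
$$\Lambda_n=\frac{vn}q-\Big[\Omega\Big(\beta'+\frac{S_n\varphi}q\Big)-\Omega(\beta')\Big].$$
The next lemma says that $\Omega(\beta')$ is a clock which advances at speed $v/q$ and stops while the orbit is in $Z$.

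**Lemma 7.** *For each fixed $k\in\mathbb N$,*
$$\limsup_{q\to\infty}\Big\|\Lambda_{kq}-\frac vqZ_{kq}\Big\|_{L^1(\mu)}\le2v\gamma k .$$

*Proof.* Where $\varphi\ne0$, the density of $\mu'$ is independent of $\theta$. Integrating first in $\theta$ and using (2.2) gives $\mathbb E_{\mu'}(\varphi\mid\beta')=v/w_0(\beta')$.

Let $f=w(\beta')\varphi-v$. By Proposition 5, its $F'$-ergodic averages converge to $v(w/w_0-1)\circ\beta'$, whose $L^1(\mu')$-norm is less than $v\gamma$. Fix $n_*$ with
$$\|S^{F'}_{n_*}f\|_{L^1(\mu')}<2v\gamma n_* .$$

Put $f_q=f+v1_Z$. For almost every $\xi$ and each fixed $i$, we have $F^i\xi\to F'^i\xi$, and $F^i\xi\notin Z$ for large $q$. By dominated convergence,
$$\|S^F_{n_*}f_q\|_{L^1(\mu')}\to\|S^{F'}_{n_*}f\|_{L^1(\mu')}.$$
Moreover, $f_q=0$ on $Z$, and
$$\mu(Z\setminus F^{-1}Z)=\mu(F^{-1}Z\setminus Z)\le\mu'(\Sigma\times J)\to0 .$$
So the contribution of $\mu-\mu'$ tends to zero. Cutting $[0,kq)$ into blocks of length $n_*$ gives $\|S_{kq}f_q\|_{L^1(\mu)}\le2v\gamma kq+O(1)$.

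Finally, uniform continuity of $w$ gives $\Lambda_{kq}-\frac vqZ_{kq}=-\frac1qS_{kq}f_q+o(1)$ uniformly. ∎

**Proposition 8.** *For every $\varepsilon\in(0,1)$ there is $\omega=\omega(\varepsilon)>0$, independent of $F'$, with the following property. Suppose all level sets of $\mathcal C'=\lfloor N'\beta'\rfloor$ have $\mu'$-measure less than $\omega$. Given $N\ge2$ and $\eta$ as above, one can choose $b$ so that the following holds for all large $q$ in (5.1).*

*With $\mathcal C=\lfloor N\beta\rfloor$, there are $n\in\mathbb N$ and a set $X$ with $\mu(X^c)<\varepsilon$ such that*
$$\#\{0\le i<n:\mathcal C'(F^i\xi)=\mathcal C'(F^i\xi')\}\le\varepsilon n\tag{5.2}$$
*whenever $\xi,\xi'\in X$ and $\mathcal C(\xi)\ne\mathcal C(\xi')$.*

*Proof.* **Parameters.** Put $m=\lceil4/\varepsilon\rceil$ and $\epsilon_1=\varepsilon^2/100$. Fix an integer $T_0$ with $vT_0\ge10(c_++1)$. Let $t$ be given by Lemma 6 for $\epsilon_1/(2T_0)$, and put $T=tT_0$. Choose $\omega<c_-/40$ so small that $CmT\omega<\epsilon_1/2$, for the constant $C$ in Step 3. These choices depend only on $\varepsilon$.

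Choose $0<b_0<\dots<b_{N-1}\le\eta$, with $b_{N-1}$ and all ratios $b_j/b_{j+1}$ sufficiently small in terms of the preceding parameters and $N$. Choose $b$ so that $b\le b_j$ on $1+[j/N,(j+1)/N)$, with equality outside finitely many intervals of total length less than $\epsilon_1/(2c_+)$.

The sets $Y_j=\{\mathcal C=j\}$ are invariant. On $Z$ we have $\beta=q\theta-1$, so
$$\mu(Z\cap Y_j)\le Cb_j/N+o(1).\tag{5.3}$$
By the Riemann–Lebesgue lemma in $\theta$, the variable $\beta$ is asymptotically uniformly distributed under $\mu'$. Hence the invariant set
$$Y=\bigcup_j\{\xi\in Y_j:b(1+\beta(\xi))=b_j\}$$
satisfies $\mu(Y^c)<\epsilon_1$ for large $q$.

Set
$$k_j=\Big\lceil\frac{56\ell\omega}{vb_j}\Big\rceil\ge4,\qquad n_j=k_jTq .$$
By Lemma 7, we can take $\gamma<\omega$ so small that, for large $q$ and outside a set of measure $\epsilon_1$,
$$\Big|\Lambda_n-\frac vqZ_n\Big|<\frac\omega2\quad\text{for all }n\in\{T_0q,\,Tq\}\cup\{ln_j:1\le l\le m,\ 0\le j<N\}.\tag{5.4}$$
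Put $\bar w=\int w$. Then $c_-/2\le\bar w\le c_++1$ and $\Omega(\cdot+1)=\Omega+\bar w$.

**Step 1: most orbits hit $\mathbf H$ before time $Tq$.** By (5.3) and Markov's inequality, outside a set of measure $\epsilon_1$ we have $Z_n\le n/4$ for both $n=T_0q$ and $n=Tq$. Where (5.4) also holds, the clock advances by at least $vn/(2q)$ in these times. Thus
$$S_{T_0q}\varphi\ge5q,\qquad S_{Tq}\varphi\ge5tq .$$
By (4.1), the orbit visits $\mathbf B$ by time $T_0q$, and at least $t+1$ times before time $Tq$.

The points that enter the exceptional set of Lemma 6 by time $T_0q$ have measure at most $\epsilon_1$. Therefore the set $\mathcal N$ of points that avoid $\mathbf H$ during $[0,Tq)$ satisfies $\mu(\mathcal N)\le3\epsilon_1$.

**Step 2: a lower bound for the delay.** Divide $[0,n_j)$ into $k_j$ blocks of length $Tq$. Outside a subset of $Y_j$ of measure $2\mu(\mathcal N\cap Y_j)$, at least half of the blocks contain a visit to $\mathbf H$. For points of $Y_j\cap Y$, each such visit has $a(\theta)=qb_j$. By (4.2), for large $q$,
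$$\frac vqZ_{n_j}\ge\Big(\frac{k_j}2-1\Big)\Big(\frac{vb_j}\ell-\frac vq\Big)\ge7\omega .$$
Summed over $j$, the exceptional sets, including $Y^c$, have measure at most $7\epsilon_1$.

**Step 3: upper bounds for the delay.** By invariance and (5.3),
$$\int_{Y_i}\frac vqZ_{mn_j}\,d\mu\le C'mT\omega\,\frac{b_i}{Nb_j}+o(1).$$
Taking $i=j$, the points of $Y_j$ where $\frac vqZ_{mn_j}>c_-/8$ have total measure, summed over $j$, at most $CmT\omega+o(1)<\epsilon_1$.

Taking $i<j$, the points of $Y_i$ where $\frac vqZ_{mn_j}>\omega/2$ have total measure less than $\epsilon_1$, by the choice of the ratios $b_i/b_j$.

Combining these bounds with (5.4), we obtain a set $\Gamma$ with $\mu(\Gamma^c)\le10\epsilon_1$ such that, for $i<j$ and $1\le l\le m$,
$$|\Lambda_{ln_j}|<\omega\ \text{ on }\Gamma\cap Y_i,\qquad 6\omega<\Lambda_{ln_j}<\bar w/2\ \text{ on }\Gamma\cap Y_j.\tag{5.5}$$

**Step 4: the clocks cannot stay synchronized.** Let $n=m\max_jn_j$. Let $X$ consist of the points whose orbits spend at most $\varepsilon n/4$ of the times in $[0,n)$ outside $\Gamma$. Then $\mu(X^c)\le40\epsilon_1/\varepsilon<\varepsilon$.

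Take $\xi\in X\cap Y_i$ and $\xi'\in X\cap Y_j$ with $i<j$. Let $\mathcal I$ be the set of times in $[0,n)$ when both orbits are in $\Gamma$ and their $\mathcal C'$-values agree.

Each interval defining $\mathcal C'$ has $w$-integral less than $2\omega$. So whenever the $\mathcal C'$-values agree, the two clocks differ by less than $2\omega$ modulo $\bar w$. If both $k$ and $k+ln_j$ belonged to $\mathcal I$, with $1\le l\le m$, then
$$\Lambda_{ln_j}(F^k\xi')-\Lambda_{ln_j}(F^k\xi)$$
would be within $4\omega$ of $\bar w\mathbb Z$. By (5.5) it lies in $(5\omega,\bar w/2+\omega)$. This is impossible, since $\bar w>20\omega$.

The $m+1$ translates $\mathcal I+ln_j$, $0\le l\le m$, are therefore disjoint subsets of $[0,2n)$. Thus $|\mathcal I|\le\varepsilon n/2$. Adding the times when either orbit is outside $\Gamma$ gives (5.2). ∎

## 6. The limit is K but not Bernoulli

We use the following standard concentration property.

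**Lemma 9.** *Let $F$ be a Bernoulli shift on a countable alphabet, with probability measure $\mathbb P$. Let $\mathcal C$ be a finite-valued measurable function, and let $\epsilon>0$. For all large $n$, and all sets $E,E'$ of probability at least $1/3$, there is a coupling $\Pi$ of $\mathbb P(\cdot\mid E)$ and $\mathbb P(\cdot\mid E')$ with*
$$\int\frac1n\#\{0\le i<n:\mathcal C(F^i\xi)\ne\mathcal C(F^i\xi')\}\,d\Pi<\epsilon .$$

*Proof.* Approximate $\mathcal C$, with error probability less than $\epsilon/12$, by a function of the coordinates in $[-d,d]$. Each conditional measure has density at most $3$. So its marginal on the coordinates in $[-d,n+d)$ has relative entropy at most $\log3$ with respect to the product measure.

Marton's inequality [Ma] says that a law with relative entropy $\mathsf H$ with respect to a product measure on $k$ coordinates can be coupled to it with at most $\sqrt{k\mathsf H}$ differing coordinates on average. Gluing two such couplings, we couple the two conditional measures with $O(\sqrt n)$ expected differences in this window. Each difference affects at most $2d+1$ values of the approximating function. The integral is therefore at most $\epsilon/2+O(n^{-1/2})$. ∎

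**Construction.** Let $\varepsilon_k=c_-2^{-k}/100$ for $k\ge1$. We construct systems $F_k=F_{p_k/q_k,a_k}$, with invariant measures $\mu_k$ and invariant functions $\beta_k$ and $\mathcal C_k=\lfloor N_k\beta_k\rfloor$. All level sets of $\mathcal C_k$ will have $\mu_k$-measure less than $\omega(\varepsilon_{k+1})$.

Start with $p_0/q_0=0/1$, $a_0=0$ and $N_0$ large. At step $k$, choose an even $N_k$ with $c_+/N_k<\omega(\varepsilon_{k+1})/2$. Apply Proposition 8 to $F_{k-1}$, with $\varepsilon_k$, $N_k$ and a small $\eta_k\le2^{-k}$. This gives a function $b^{[k]}$. Choose $q_k>8q_{k-1}$ so large that the proposition applies and
$$\|b^{[k]}\|_{C^k}\le\log q_k.\tag{6.1}$$

Let $n_k$ be the time given by the proposition. Put
$$L_k=k(n_1+\dots+n_k),\qquad E_k=\{\mathcal C_k<N_k/2\}.$$
Recall that $\beta_k$ is asymptotically uniform under $\mu_{k-1}$, and that $\mu_k-\mu_{k-1}$ has mass $O(\eta_k)$. So for small $\eta_k$ and large $q_k$, the level sets of $\mathcal C_k$ have the required measure, and $(F,\mu)=(F_k,\mu_k)$ has these properties:

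- **(I$_k$)** There is a set $X_k$ with $\mu(X_k^c)<\varepsilon_k$ on which (5.2) holds for $\mathcal C_{k-1},\mathcal C_k,n_k,\varepsilon_k$.
- **(II$_k$)** The normalized measure of $E_k$ lies in $(1/3,2/3)$.
- **(III$_k$)** Outside a set of measure less than $1/k$, we have $\mathcal C_k\circ F^i=\mathcal C_k$ for $0\le i<L_k$.

Keep the functions $\mathcal C_j$ fixed. These properties are then open conditions on the joint distribution of finitely many functions $\mathcal C_j\circ F^i$. For (I$_k$), describe $X_k$ by the list of words $(\mathcal C_k,\mathcal C_{k-1},\dots,\mathcal C_{k-1}\circ F^{n_k-1})$ that occur on it.

Suppose $\alpha\to p_k/q_k$, and suppose $a-a_k$ tends to zero in $L^1$ with support shrinking to $\{0\}$. Then $\mu_a\to\mu_k$ in total variation, and $F_{\alpha,a}^i\to F_k^i$ almost everywhere for each $i$. The $\mathcal C_j$ are almost everywhere continuous, so the joint distributions converge.

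We may therefore choose the later $\eta_j$ so small, and the later $q_j$ so large, that all the properties (I$_k$)–(III$_k$) hold for
$$\alpha=\lim_k\frac{p_k}{q_k},\qquad a(\theta)=\sum_{k\ge1}q_k\,b^{[k]}(q_k\theta).$$

The summands have disjoint supports. We have $\int a\le1$ and $\theta a\le1$, and (6.1) gives $\theta^{j+1}a^{(j)}(\theta)=O(\log(1/\theta))$ for each $j$. So $a$ is admissible.

Also $0<q_k\alpha-p_k<2/q_{k+1}\to0$, so $\alpha$ is irrational. By Lemma 1 and Proposition 5, **$F=F_{\alpha,a}$ is a smooth volume-preserving K-diffeomorphism.**

**$F$ is not Bernoulli.** Let $\Pi$ be any coupling of $\mu(\cdot\mid E_k)$ and $\mu(\cdot\mid E_k^c)$. By (II$_k$), each marginal is at most $(3/c_-)\mu$. For $0\le j\le k$, put
$$d_j=\int\frac1{L_k}\#\{0\le i<L_k:\mathcal C_j(F^i\xi)\ne\mathcal C_j(F^i\xi')\}\,d\Pi .$$
By (III$_k$), $d_k\ge1-6/(c_-k)$.

Suppose that at time $i$ both orbits lie in $X_j$ and their $\mathcal C_j$-values differ. By (I$_j$), their $\mathcal C_{j-1}$-values differ for a proportion at least $1-\varepsilon_j$ of the times in $[i,i+n_j)$. Averaging over $i<L_k$ and integrating gives
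$$d_{j-1}\ge d_j-\varepsilon_j-\frac{6\varepsilon_j}{c_-}-\frac{n_j}{L_k}.$$
Summing over $j$, we obtain
$$d_0\ge1-\frac7{100}-\frac6{c_-k}-\frac1k>\frac12$$
for large $k$ and every coupling $\Pi$.

The entropy of $F$ is finite. If $F$ were Bernoulli, Lemma 9 would apply to $\mathcal C_0$. Since $L_k\to\infty$, it would contradict the last inequality.

## 7. Passing to an arbitrary three-manifold

So far, $\sigma$ was any function with the properties listed in §2.1. We now choose it to fit $M$.

For a Riemannian metric on $M$, the complement of the cut locus of a point has full measure and is diffeomorphic to $\mathbb R^3$. Removing a straight line leaves an open set $U$ of full measure, diffeomorphic to $(S^2\setminus\{e\})\times\mathbb T$.

Use polar coordinates $\sqrt Ie^{i\nu}$ around $e$. Give this product a volume form of finite mass, equal to $dI\,d\nu\,d\theta$ on $\{0<I<1\}$. The Greene–Shiohama theorem [GS] says that two positive volume forms of equal finite mass on a connected oriented open manifold are related by a diffeomorphism. So there is a diffeomorphism
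$$\Phi:(S^2\setminus\{e\})\times\mathbb T\to U$$
taking this form to a constant multiple of $\mathrm{vol}$.

Let $V_i$ be the vector field (2.1) with $\sigma(I)$ replaced by $\tau(I-2^{-i})$. Its push-forward by $\Phi$ vanishes near $M\setminus U$. It therefore extends smoothly to the compact neighbourhood $(M\setminus U)\cup\Phi(\{I\le1/2\})$ of $M\setminus U$.

Choose $c_i>0$ decreasing so fast that $\sum c_i\Phi_*V_i$ converges in $C^\infty$ on this neighbourhood, and $\sum c_i\tau(I-2^{-i})$ converges in $C^\infty$ on compact sets. Let $\sigma$ equal the latter sum near $0$. Continue it convexly so that $\sigma'$ reaches $1$ before $\sigma$ reaches $s_0$, and stays equal to $1$ afterwards.

Construct $F$ with this $\sigma$. Since $\varphi=0$ on $Q_3$, near $\{e_3\}\times\mathbb T$ the map $F$ is the time-one map of (2.1). By Lemma 1, we can identify its phase space smoothly with $S^2\times\mathbb T$, preserving the coordinates $(I,\nu,\theta)$ near that circle.

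Transport $F$ to $U$ by $\Phi$, and extend it by the identity on $M\setminus U$. Near $M\setminus U$, the extension is the time-one map of the smooth vector field $\sum c_i\Phi_*V_i$. It is therefore a $C^\infty$ diffeomorphism of $M$. Its invariant measure is smooth and positive, being a constant multiple of $\mathrm{vol}$ near $M\setminus U$. Since $U$ has full measure, the new system is isomorphic to $F$.

Finally, by Moser's theorem [Mo], any two smooth positive probability densities on a closed connected manifold are related by a diffeomorphism. Conjugating by one, we may take the normalized invariant measure to be $\mathrm{vol}$. This proves the Theorem. ∎
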